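\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\newcommand{\del}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\ls}{\lesssim}
\newcommand{\Step}[1]{\medskip\noindent\underline{Step #1}}

\begin{document}

\title{Vanishing Viscosity in Three Dimensions When Inflow Meets Outflow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The inviscid limit of the Navier--Stokes equations with prescribed injection and suction is known in smooth domains where inflow and outflow occupy different components of the boundary \cite{TW,GHT,MWW}. This excludes the ball, on whose boundary the normal velocity must change sign. We prove the limit in every smooth three-dimensional domain diffeomorphic to a ball, provided the boundary velocity crosses the dividing curves from the inflow side to the outflow side. The data are smooth and compatible, and need not be small, analytic or symmetric. On a time interval independent of the viscosity $\nu$, all suitable weak solutions converge at the sharp rate $\sqrt\nu$ to an Euler flow whose vorticity may be unbounded. We also compute the limiting energy dissipation.
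\end{abstract}
\maketitle

\section{Introduction}
Whether a viscous incompressible flow with Dirichlet boundary data converges to an Euler flow as the viscosity vanishes is a classical open question. At an impermeable wall the answer is known only under special assumptions, such as analyticity or symmetry; see the survey \cite{MM}. Permeable walls are better understood. Suction compresses the boundary layer and stabilizes it, so that general smooth data can be treated as long as the suction does not degenerate. On a connected boundary, however, it always degenerates, because the total flux is zero.

Let $\Omega\subset\mathbb R^3$ be a smooth bounded domain diffeomorphic to a ball, with boundary $\Gamma$ and outward normal $n$. We study
\begin{equation}\label{NS}
\del_tu^\nu+u^\nu\cdot\nabla u^\nu+\nabla p^\nu=\nu\Delta u^\nu,\qquad \dv u^\nu=0,\qquad u^\nu|_\Gamma=g,\qquad u^\nu|_{t=0}=u_0 .
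\end{equation}
Here $g(t,x)$ and $u_0$ are smooth, $\dv u_0=0$ and $u_0|_\Gamma=g(0)$. The normal velocity $U=g\cdot n$ is independent of time. Put $\Gamma_\pm=\{\pm U>0\}$ and $\Sigma=\{U=0\}$. The expected limit solves
\begin{equation}\label{Euler}
\del_tu+u\cdot\nabla u+\nabla p=0,\qquad \dv u=0,\qquad u|_{\Gamma_-}=g,\qquad u\cdot n|_\Gamma=U,\qquad u|_{t=0}=u_0 .
\end{equation}
We impose the usual compatibility conditions: the derivatives $\del_t^ju(0)$, computed from $u_0$, the equation and $u\cdot n=U$, agree with $\del_t^jg(0)$ on $\Gamma_-$ for all $j$. We also assume
\begin{equation}\label{glide}
g(0,\cdot)\cdot\nabla_\Gamma U>0\qquad\text{on }\Sigma .
\end{equation}
Thus $\Sigma$ is a finite union of smooth curves, which $g$ crosses from $\Gamma_-$ to $\Gamma_+$. This is an open condition. It holds for a uniform stream through any body with positive curvature.

The $L^2$ limit for flow through a domain with edges was first studied by Alekseenko \cite{Al}. Temam and Wang \cite{TW} proved convergence in a periodic channel and identified the outflow layer of width $\nu/U$. Their theorem was extended to curved domains in \cite{GHT} and to oblique injection and suction in \cite{MWW}. Two-sided bounds for the dissipation are given in \cite{YMMV}. In \cite{TW,GHT,MWW,YMMV}, inflow and outflow occur on separate components of the boundary. The same is assumed in the existence theory for \eqref{Euler} in \cite{GKM}, which builds on \cite{AKM}. The analytic theory in \cite{KOS} prescribes only the normal velocity. Points where the flow is tangent to the boundary have been analysed for linear scalar convection--diffusion equations \cite{Gr,JT}, where the maximum principle is available.

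Our main result, Theorem~\ref{thm:main}, removes the separation of inflow and outflow under \eqref{glide}. We show that \eqref{Euler} has a solution on some interval $[0,T]$, and that suitable weak solutions of \eqref{NS} satisfy
\begin{equation}\label{limits}
\frac1\nu\|u^\nu(t)-u(t)\|_{L^2}^2\to\int_{\Gamma_+}\frac{|J(t)|^2}{2U},\qquad
\nu\int_0^t\|\nabla u^\nu\|_{L^2}^2\to\frac12\int_0^t\!\!\int_{\Gamma_+}U|J|^2
\end{equation}
as $\nu\to0$, uniformly for $t\le T$. Here $J=(u-g)|_\Gamma=O(U)$ is the slip of the Euler flow.

The difficulty is that fluid entering near $\Sigma$ may carry vorticity of size $1/|U|$. Then $\nabla u$ is unbounded and the usual relative energy estimate fails. Our main tool is an energy weight that decreases along the flow fast enough to absorb $\nabla u$, but remains a Muckenhoupt weight uniformly in $\nu$, so that the pressure can be controlled. Such a weight destroys the cancellation of the cubic term. In three dimensions we can absorb this term only if the energy of the error near $\Sigma$ is $o(\nu^2)$. To reach this accuracy we extract the singular part of $u$, replace it by an exact viscous profile, and compare two different weights.

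Section~\ref{sec:comp} contains the stability argument and the proof of \eqref{limits}. The Euler flow is constructed in Section~\ref{sec:euler}, and its viscous regularization in Section~\ref{sec:reg}. The last two sections use only the notation of Section~\ref{sec:comp}.

\section{Comparison with the Euler Flow}\label{sec:comp}
In this section we prove \eqref{limits}. Fix a smooth divergence-free field $G$ with $G|_\Gamma=g$ and $G(0)=u_0$. Let $u^\nu$ be a weak solution of \eqref{NS} with $v=u^\nu-G\in C_wL^2\cap L^2H^1_0$. Its pressure lies in $L^{4/3}L^2$, by the Stokes estimate recalled below. Following \cite{CKN}, we call $u^\nu$ \emph{suitable} if
\begin{equation}\label{suit}
\Big[\tfrac12\int\varphi|v|^2\Big]_s^t+\int_s^t\!\!\int\Big(\nu\nabla v:\nabla(\varphi v)-\big(\tfrac12|v|^2u^\nu+p^\nu v\big)\cdot\nabla\varphi+\varphi v\cdot(\del_tG+u^\nu\cdot\nabla G-\nu\Delta G)\Big)\le0
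\end{equation}
for every $0\le\varphi\in C^\infty(\overline\Omega)$, for $s=0$ and almost every $s>0$, and for all $t\ge s$. Leray's construction produces such solutions. Indeed, smooth the first factor of $v\cdot\nabla v$ by a resolvent of the Stokes operator. The corresponding form of \eqref{suit} is an equality, and it passes to the limit as an inequality.

\begin{thm}\label{thm:main}
Let $\Omega,g,u_0$ satisfy the assumptions of the introduction. There exist $T>0$ and a solution $u\in C^{1/2}([0,T]\times\overline\Omega)$ of \eqref{Euler} such that every family of suitable weak solutions of \eqref{NS} satisfies \eqref{limits}, uniformly on $[0,T]$. In particular, for small $\nu$,
\[
\|u^\nu-u\|_{L^\infty(0,T;L^2(\Omega))}\le C\sqrt\nu .
\]
\end{thm}

\begin{rmk}
The tangential part of $g$ on $\Gamma_+$ does not enter \eqref{Euler}. Hence $J\not\equiv0$ in general, and then the rate is sharp and the limiting dissipation is positive. We do not treat tangencies that violate \eqref{glide}, or Leray--Hopf solutions that are not suitable.
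\end{rmk}

\noindent{\it Notation.} Let $y$ be smooth, positive in $\Omega$, and equal to the distance to $\Gamma$ near $\Gamma$. Let $b$ be a smooth extension of $U$, constant along normals near $\Gamma$. Set
\[
\alpha=\nu^{1/3},\qquad \rho=(b^2+y)^{1/2},\qquad r=(b^2+y^2+\alpha^2)^{1/2},\qquad L=\frac{b^2}{\nu}e^{-by/2\nu}\mathbf 1_{\{b\ge\alpha\}} .
\]
Then $r\ls\rho+\alpha$, $L\ls\min(\nu/y^2,|b|/y)$ and $\int_0^\infty L\,dy\le2|b|$. Implied constants are independent of $\nu$ and $T$. We write $\|\cdot\|$ for the $L^2(\Omega)$ norm and $Q$ for the orthogonal projection onto gradients.

\medskip
We use three classical results.
\begin{enumerate}
\item[(K)] A field $V$ tangent to $\Gamma$ satisfies $V(x)=\int_\Omega K(x,x')(\dv V,\curl V)(x')\,dx'$, where $|\nabla_x^i\nabla_{x'}^jK|\ls|x-x'|^{-2-i-j}$. This is the Green's matrix estimate \cite{So} for the vector Laplacian with boundary conditions $V\cdot n=0$, $\curl V\times n=0$.
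\item[(W)] The projection $Q$, and the map $\Delta\psi\mapsto\nabla^2\psi$ for $\del_n\psi=0$, are bounded on $L^2$ with any $A_2$ weight, with a norm controlled by the $A_2$ constant. Indeed, by (K) they are Calder\'on--Zygmund operators; see \cite{CF}.
\item[(S)] If $\del_tw-\nu\Delta w+\nabla P=f$ and $\dv w=0$, with zero initial and boundary data, then $\|(\del_tw,\nabla P)\|_{L^sL^q}\ls\|f\|_{L^sL^q}$ for $1<s,q<\infty$ \cite{GS}. The constant is independent of the time interval, and hence, by rescaling time, of $\nu$.
\end{enumerate}

The first lemma summarizes Sections~\ref{sec:euler} and~\ref{sec:reg}, where it is proved.

\begin{lem}\label{lem:app}
Let $0<\kappa\le1/24$. On some interval $[0,T_0]$ there is a $C^{1/2}$ solution $u$ of \eqref{Euler} with $|\nabla u|\ls1/\rho$, $J=O(U)$, $u\cdot\nabla y=-b+O(y)$, and $u\cdot\nabla b\ge c>0$ near $\Sigma$. For small $\nu$ there is a divergence-free $C^2$ field $u^a$ with $u^a|_\Gamma=g$, $u^a(0)=u_0$ and
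\[
\del_tu^a+u^a\cdot\nabla u^a-\nu\Delta u^a+\nabla p^a=R,
\]
such that
\begin{align}
|R|&\ls\nu^{1-2\kappa}\Big(\frac1{r\rho}+\frac Lb\Big), &
|\nabla u^a|&\ls1+(t+\nu^{1/4})\Big(\frac1{\rho+\alpha}+L\Big),\label{app1}\\
|u^a-u|&\ls\nu^{1-2\kappa}\Big(\frac1{(\rho+\alpha)^2}+\frac1r\Big)+\frac{\nu L}b, &
|(u^a-u)\cdot\nabla y|&\ls\frac{\nu^{1-2\kappa}}r .\label{app2}
\end{align}
Extend $J$ along normals and cut it off away from $\Gamma$. On each set $\{b\ge b_0\}$ with $b_0>0$, the field $u^a-u+Je^{-by/\nu}$ is $O(\nu^{1-2\kappa})$ and its gradient is $O(\nu^{-2\kappa})$.
\end{lem}

Let $m$ be a large integer, fixed below independently of the data, and put $a=m^{-2}$, $\kappa=m^{-4}$. With $\theta_1=1/2$ and $\theta_2=a$, our weights are
\[
\varphi_j=\Big(\frac r\alpha\Big)^{a\theta_j}(1+h)^{-a},\qquad h=\frac{r^2\xi^m}{\alpha^2},\qquad \xi=1+\frac br,\qquad j=1,2 .
\]
Note that $\varphi_2=(\alpha/r)^{a/2-a^2}\varphi_1\le\varphi_1$.

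\begin{lem}\label{lem:wt}
Let $\varphi$ be $\varphi_1$ or $\varphi_2$, and let $\nu$ be small.

\noindent(a) $(\alpha/r)^{2a}\ls\varphi\le(r/\alpha)^{a/2}$, and $|\nabla^i\varphi|\ls\varphi\, r^{-i}(r/\alpha)^{2i/m}$ for $i=1,2$. Where $b\ge0$, we have $\varphi\ls1$ and $|\nabla\varphi|\ls\varphi/r$.

\noindent(b) $u^a\cdot\nabla\varphi\le(C-c/r)\varphi$ for some $c>0$.

\noindent(c) For $|s|\le1$ and $|s'|\le2$, the weight $r^s\varphi^{s'}$ is in $A_2$, uniformly in $\nu$.

\noindent(d) $\displaystyle\nu^{2-4\kappa}\int\varphi\Big(\frac1{r\rho^2}+\frac L{b^2}\Big)\ls\cF$, where $\cF=\nu^{2-5\kappa}\alpha^{-\frac a2+\frac a{16m}}$.
\end{lem}

\begin{proof}
(a) Put $H=h/(1+h)$. The bounds follow from $|\nabla^i\xi|\ls r^{-i}$ and $H\xi^{-i}\le h^{i/m}\xi^{-i}=(r/\alpha)^{2i/m}$. Where $b\ge0$, use $1\le\xi\le2$.

(b) Regard $\varphi$ as a function of $(b,y)$. Then
\[
-\del_b\log\varphi=\frac ar\Big[H\Big(m-(m-2)\frac br\Big)-\theta\frac br\Big],\qquad
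\del_y\log\varphi=\frac{ay}{r^2}\Big[\theta-2H+\frac{mHb}{r\xi}\Big].
\]
The first bracket is bounded. It is at least $1/2$ if $b\ge0$, at least $2^{-m}$ if $-r/2\le b\le0$, and at least $\theta/2$ if $b\le-r/2$. Since $y^2\le2r^2\xi$, the second formula gives $-b\,\del_y\log\varphi\le C$ and $y|\del_y\log\varphi|\le C$. By Lemma~\ref{lem:app}, $u^a$ is bounded, $u^a\cdot\nabla b\ge c$ near $\Sigma$, and
\begin{equation}\label{normal}
u^a\cdot\nabla y=-b+O(y+\nu^{1/2}).
\end{equation}
Finally, $\nu^{1/2}|\del_y\varphi|=o(\varphi/r)$ as in (a). This proves (b).

(c) Put $d=\operatorname{dist}(\cdot,\Gamma_-)+\alpha$. Then $r\approx\operatorname{dist}(\cdot,\Sigma)+\alpha$ and $\xi\approx d^2/r^2$. So $r^s\varphi^{s'}$ is comparable to the maximum or minimum of two constant multiples of weights $r^{s_1}d^{s_2}$, with $|s_1|\le1+C/m$ and $|s_2|\le4/m$. Powers of $r$ with exponent in $(-2,2)$, and powers of $d$ with exponent in $(-1,1)$, are in $A_2(\mathbb R^3)$ uniformly in $\alpha$. The class $A_2$ is closed under geometric means, maxima and minima.

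(d) We have $\int(r\rho^2)^{-1}\ls|\log\nu|^2$ and $\int\varphi L/b^2\ls|\log\nu|$. Let $r_1=\alpha^{1/8m}$. Where $r\le r_1$, we have $\varphi\le(r_1/\alpha)^{a/2}$. The region $r\ge r_1$, $y\le r_1^4$ contributes at most $C\alpha^{-a/2}r_1$ to the integral. Where $r\ge r_1$ and $y\ge r_1^4$, we have $\xi\gtrsim r_1^8$, so $h\gtrsim\alpha^{-1/2}$ and $\varphi\ls1$.
\end{proof}

The error $w=u^\nu-u^a$ is divergence-free and vanishes on $\Gamma$ and at $t=0$. With $P=p^\nu-p^a$,
\begin{equation}\label{weq}
\del_tw+u^a\cdot\nabla w+w\cdot\nabla u^a+w\cdot\nabla w+\nabla P-\nu\Delta w=-R .
\end{equation}
Define
\[
E_j=\int\varphi_j|w|^2,\qquad N_j^2=\int\frac{\varphi_j|w|^2}r,\qquad D_j^2=\nu\|\nabla(\sqrt{\varphi_j}\,w)\|^2 .
\]

\begin{lem}\label{lem:en}
Let $m$ be large, then $T$ small, and then $\nu$ small. Suppose that for some $t_*\le T$,
\begin{equation}\label{boot}
\sup_{[0,t_*]}E_1+\int_0^{t_*}(N_1^2+D_1^2)\le\nu^{2-a},\qquad \sup_{[0,t_*]}E_2\le\nu^{2+\kappa}.
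\end{equation}
Then for $j=1,2$, for $s=0$ and almost every $s$, and for $s\le t\le t_*$,
\begin{equation}\label{en}
E_j(t)+c\int_s^t(N_j^2+D_j^2)\le E_j(s)+C\int_s^tE_j+C(t-s)\cF+\nu^{2+1/30}.
\end{equation}
\end{lem}

\begin{proof}
We drop the index $j$ and put $W=\sqrt\varphi\,w$. Let $\nabla\psi=Q(\varphi w)$, so that $\Delta\psi=w\cdot\nabla\varphi$ and $\del_n\psi=0$. Combine \eqref{suit} with equation \eqref{NS} tested against $\varphi(u^a-G)$. This gives
\begin{equation}\label{loc}
\tfrac12[E]_s^t+\int_s^t\!\!\int\Big(\nu\nabla w:\nabla(\varphi w)-\tfrac12|w|^2(u^a+w)\cdot\nabla\varphi+\varphi w\cdot(w\cdot\nabla u^a+R)+\nabla P\cdot\nabla\psi\Big)\le0 .
\end{equation}
To evaluate the pressure term, we test \eqref{weq} against $(1-\eta)\nabla\psi$, where
\[
\eta=e^{-\tilde by/\nu},\qquad \tilde b=(b^2+\nu^{1/5})^{1/2}.
\]
Since $w\in H^1_0$ and both $w$ and $u^a$ are divergence-free, we have $\int\del_tw\cdot\nabla\psi=\int\nabla w:\nabla^2\psi=0$ and $\int(u^a\cdot\nabla w)\cdot\nabla\psi=\int(w\cdot\nabla u^a)\cdot\nabla\psi$. Therefore
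\[
\int\nabla P\cdot\nabla\psi=-\int\big((2-\eta)w\cdot\nabla u^a+(1-\eta)R\big)\cdot\nabla\psi+\int w\otimes w:\nabla^2\psi+I_1+I_2+I_3+I_4,
\]
where
\begin{gather*}
I_1=\int\eta\nabla\psi\cdot(u^a\cdot\nabla w)+\nu\nabla w:\nabla(\eta\nabla\psi),\qquad I_2=\int\eta\nabla\psi\cdot(w\cdot\nabla w),\\
I_3=\int\eta\nabla\psi\cdot\del_tw,\qquad I_4=\int\eta\nabla\psi\cdot\nabla P .
\end{gather*}

\Step{1. Linear terms.} The viscous term in \eqref{loc} equals $D^2-\nu\int|w|^2|\nabla\sqrt\varphi|^2=D^2-o(1)N^2$. By Lemma~\ref{lem:wt}(b), $-\frac12\int|w|^2u^a\cdot\nabla\varphi\ge cN^2-CE$. Hardy's inequality gives $\int L|W|^2\ls D^2$. We claim that
\begin{equation}\label{psi}
\int\frac{|\nabla\psi|^2}\varphi\ls E,\qquad\int\frac{|\nabla\psi|^2}{r\varphi}\ls N^2,\qquad\int\frac{L|\nabla\psi|^2}\varphi\ls E .
\end{equation}
The first two bounds follow from (W). For the third, note that $L\ls1$ where $y\ge r/10$. The rest of the support of $L$ is covered, with bounded overlap, by boundary boxes $B$ of size comparable to $r$, on whose doubles $b\approx r$. On such a box $\varphi$ is comparable to a constant and $r|\Delta\psi|\ls\varphi|w|$. The trace inequality and local $H^2$ regularity give
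\[
\int_BL|\nabla\psi|^2\ls\int_B|\nabla\psi|^2+r^2|\nabla^2\psi|^2\ls\int_{2B}|\nabla\psi|^2+\varphi^2|w|^2 .
\]
Dividing by $\varphi$ and summing proves the claim. Now \eqref{app1}, Lemma~\ref{lem:wt}(d) and Cauchy--Schwarz yield
\[
\int(|w||\nabla u^a|+|R|)(\varphi|w|+|\nabla\psi|)\ls E+(T+\nu^{1/4})(N^2+D^2)+\cF^{1/2}(N+D).
\]

\Step{2. Cubic terms.} By Lemma~\ref{lem:wt}(a), $r^{1/4}|\nabla\varphi|/\varphi\ls\alpha^{-3/4}\varphi_2^{1/2}$. Also $\|r^{-1/8}W\|_{L^4}^4\le N\|W\|_{L^6}^3$. Applying (W) with the weight $r^{1/2}\varphi^{-2}$, we obtain
\[
\int|w|^3|\nabla\varphi|+|w|^2|\nabla^2\psi|\ls\|r^{-1/8}W\|_{L^4}^2\,\alpha^{-3/4}E_2^{1/2}\ls\frac{E_2^{1/2}}\nu N^{1/2}D^{3/2}.
\]
By \eqref{boot} this is $o(1)(N^2+D^2)$.

\Step{3. Wall terms.} In this step $X\preceq Y$ means $X\ls\nu^{-C/m}Y$ with $C$ an absolute constant. Put $\delta=\nu^{9/10}$ and $\vartheta=e^{-y/4\delta}$, so that $\eta^{1/2}\le\vartheta^2$. Hardy's inequality and the trace inequality give
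\[
\|\vartheta w\|\ls\delta\|\nabla w\|,\qquad\|\vartheta f\|\ls\delta^{1/2}\|f\|^{1/2}\|f\|_{H^1}^{1/2}.
\]
By \eqref{boot},
\[
\|w\|_{L^\infty L^2}+\|N\|_{L^2_t}\preceq\nu,\qquad\|\nabla w\|_{L^2L^2}\preceq\nu^{1/2}.
\]
Lemma~\ref{lem:wt}(a) and Hardy's inequality show that
\[
\|\nabla\psi\|_{H^1}\preceq\min(\alpha^{-1/2}N,\alpha^{-1}\|w\|),\qquad\|\nabla\psi\|_{H^2}\preceq\alpha^{-1}\|\nabla w\| .
\]
By (W), $\|r^{-1/2}\nabla\psi\|+\|r^{1/2}\nabla^2\psi\|\preceq N$. Hence the $L^2$ norm of $\nabla\psi$ on each level surface of $y$ near $\Gamma$ is $\preceq N$, and $\|\vartheta\nabla\psi\|\preceq\delta^{1/2}N$.

By \eqref{normal},
\[
|u^a\cdot\nabla\eta+\nu\Delta\eta|\ls\nu^{-1}\tilde b(\tilde b+b)\eta+\nu^{-1/2}\eta^{1/2}\ls L+\nu^{-4/5}\vartheta^2,
\]
because $\tilde b(\tilde b+b)\ls\nu^{1/5}$ whenever $b\le\nu^{1/10}$. This cancellation on the inflow side is the reason for the choice of $\eta$. Integrating by parts and using \eqref{psi},
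\[
|I_1|\ls DE^{1/2}+\nu^{-4/5}\|\vartheta w\|\|\vartheta\nabla\psi\|+\delta\|\nabla w\|\|\nabla^2\psi\| .
\]
The time integral of the last two terms is $\preceq\nu^{-4/5}\delta^{3/2}\nu^{3/2}+\delta\alpha^{-1/2}\nu^{3/2}\ls\nu^{2+1/20}$. Next, $|I_2|\le\|\eta w\|_{L^3}\|\nabla w\|\|\nabla\psi\|_{L^6}$ and $\|\eta w\|_{L^3}\ls\delta^{1/2}\|\nabla w\|$. So $\int|I_2|\,dt\preceq\delta^{1/2}\alpha^{-1}\nu^2=\nu^{2+7/60}$.

For $I_3$ and $I_4$ we apply (S) separately to the forces $u^a\cdot\nabla w+w\cdot\nabla u^a+R$ and $w\cdot\nabla w$. Since $|\nabla u^a|\ls1/y$ and $\|R\|\preceq\nu^{1/2}$, we get $\del_tw=F_1+F_2$ and $P=P_1+P_2$ with
\[
\|(F_1,\nabla P_1)\|_{L^2L^2}\preceq\nu^{1/2},\qquad\|(F_2,\nabla P_2)\|_{L^{4/3}L^{6/5}}\preceq\nu^{5/4}.
\]
Accordingly $\del_t\psi=\psi_1+\psi_2$ with $\nabla\psi_i=Q(\varphi F_i)$ and $\Delta\psi_i=F_i\cdot\nabla\varphi$. These satisfy $\|\vartheta\nabla\psi_1\|\preceq(\delta/\alpha)^{1/2}\|F_1\|$ and $\|\nabla\psi_2\|\preceq\alpha^{-1}\|F_2\|_{L^{6/5}}$. Integrate by parts in time and use $\|\vartheta w\|_{L^4L^2}\preceq\delta^{1/2}\nu^{3/4}$. The endpoint terms and the terms with $\psi_1$ and $\psi_2$ give, in this order,
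\[
\Big|\int_s^tI_3\Big|\preceq(\delta/\alpha)^{1/2}\nu^2+\delta^{3/2}\alpha^{-1/2}\nu+\delta^{1/2}\alpha^{-1}\nu^2\ls\nu^{2+7/60}.
\]

In the $P_1$ part of $I_4$, we pair the tangential components on each level surface in $H^{-1/2}\times H^{1/2}$. On such a surface $\eta$ has Lipschitz norm $O(\nu^{-1/10}\vartheta)$. For the normal components we apply Hardy's inequality to $\del_y\psi$. The result is at most $C\delta\nu^{-1/10}\|\nabla P_1\|\|\nabla\psi\|_{H^1}$, whose time integral is $\preceq\nu^{2+2/15}$.

The $P_2$ part equals $-\int P_2\dv(\eta\nabla\psi)$, and near $\Gamma$
\[
|\dv(\eta\nabla\psi)|\ls\vartheta\big(|\Delta\psi|+|\del_y\psi|/y+\nu^{-1/10}|\nabla\psi|\big).
\]
Here $\del_y\psi/y$ is an average of $\del_y^2\psi$ along a normal. The trace inequality therefore gives $\|\dv(\eta\nabla\psi)\|_{L^4L^2}\preceq\delta^{1/2}\alpha^{-1}\nu^{3/4}$. Normalizing $P_2$ to have mean zero, we have $\|P_2\|_{L^{4/3}L^2}\preceq\nu^{5/4}$. So this part contributes $\preceq\nu^{2+7/60}$.

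Fix $m\ge400$ so large that $C/m<1/60$ in all these bounds. Then choose $T$ small enough to absorb the terms in Step 1. This proves \eqref{en}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume \eqref{boot}. By \eqref{en} with $j=1$, $s=0$ and Gronwall's inequality,
\begin{equation}\label{first}
\sup E_1+\int_0^{t_*}(N_1^2+D_1^2)\ls\cF=o(\nu^{2-a}).
\end{equation}
Since $\cF>\nu^2$, this does not yet give the second bound in \eqref{boot}. Let $t\le t_*$. If $t\le\alpha^{2a}$, take $s=0$. Otherwise choose an admissible $s\in[t-\alpha^{2a},t]$ with $N_1^2(s)\ls\alpha^{-2a}\cF$. Splitting $\Omega$ at $r=\alpha^{4a}$, we find
\[
E_2(s)\le\alpha^{4a}N_1^2(s)+\alpha^{(1-4a)(a/2-a^2)}E_1(s)\ls\alpha^{a/2-3a^2}\cF .
\]
Now \eqref{en} with $j=2$ gives
\[
E_2(t)\ls\alpha^{a/2-3a^2}\cF+\nu^{2+1/30}\ls\nu^{2+(m/48-6)\kappa}=o(\nu^{2+\kappa}).
\]
Thus both bounds in \eqref{boot} improve themselves. For fixed $\nu$, \eqref{loc} bounds $E_j(t)-E_j(s)$ by the integral over $[s,t]$ of an integrable function. Hence \eqref{boot} holds for small $t_*$, and it extends beyond any time before which the improved bounds hold. It therefore holds with $t_*=T$. By \eqref{first} and Lemma~\ref{lem:wt}(a),
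\[
\|w\|_{L^\infty L^2}+\sqrt\nu\,\|\nabla w\|_{L^2L^2}\ls\nu^{9/10}.
\]

It remains to prove \eqref{limits} for $u^a$. By \eqref{app1} and \eqref{app2}, the region $\{b\le b_0\}$ contributes $O(b_0^2)+o(1)$ to both quantities. On $\{b\ge b_0\}$ we may replace $u^a-u$ by $-Je^{-by/\nu}$, and we recall that $\nabla u\in L^\infty L^2$. Integrating in $y$ and letting first $\nu\to0$, then $b_0\to0$, gives \eqref{limits}.
\end{proof}

\section{The Euler Flow near the Dividing Curves}\label{sec:euler}
In this section we solve \eqref{Euler} and identify the singular part of the solution.

\medskip
\noindent{\it Notation.} Near $\Sigma$ we use coordinates $(b,z,y)$, where $z$ parametrizes $\Sigma$ and is constant along normals. We regard $f|_\Sigma$ as a function of $(t,z)$, and set $\lambda=(g\cdot\nabla_\Gamma U)|_\Sigma$, which is positive for small $t$. Let $\cT$ consist of $\del_t$ and finitely many smooth fields generating all fields tangent to $\Gamma$. Define $\cZ$ in the same way for the fields tangent to both $\Gamma$ and $\Sigma$. Near $\Sigma$ we may take $\cZ=\{\del_t,\del_z,b\del_b,y\del_b,y\del_y\}$ and $\cT=\cZ\cup\{\del_b\}$. Put $\cV=\cZ\cup\{\rho^2\del_{x_i}\}$. The symbol $\cV^{\le j}$ stands for all products of at most $j$ of these fields. With $B_x=\Omega\cap B(x,c\rho(x)^2)$ and $c$ small, set
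\[
\|f\|_{j,\gamma}=\sup_{t,x}\rho(x)^\gamma\Big(\frac1{|B_x|}\int_{B_x}|\cV^{\le j}f|^6\Big)^{1/6}.
\]
By Sobolev's inequality, $\rho^\gamma|\cV^{\le j-1}f|\ls\|f\|_{j,\gamma}$. We write $f\in S^s$ if $|\cV^{\le j}f|\ls\rho^s$. In the next theorem $j=10$. In its proof $j$ is large and may drop by a fixed amount at each step.

\begin{thm}\label{thm:euler}
Let $0<\kappa<1/2$. On some interval $[0,T_0]$, problem \eqref{Euler} has a solution of the form
\begin{equation}\label{exp}
u=G+A\big(b+\sqrt{b^2+2\lambda y}\,\big)+u_1,\qquad u_1\in S^{2-\kappa},\quad\cT u_1\in S^{1-\kappa}.
\end{equation}
Here $A$ is a $C^{10}$ vector field supported near $\Sigma$, with $A\cdot\nabla y=0$. Both $A$ and $u_1$ vanish at $t=0$. Moreover $u_1=0$ on $\Gamma_-$ and $u_1\cdot n=0$ on $\Gamma$.
\end{thm}

\begin{rmk}
The amplitude $A|_\Sigma$ depends on the pressure and is part of the unknown. Wherever it is nonzero, $u$ is exactly $C^{1/2}$ and its vorticity is unbounded.
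\end{rmk}

We begin with the elliptic estimates.

\begin{lem}\label{lem:ell}
Let $V\in L^2$ be tangent to $\Gamma$, and let $F=(\dv V,\curl V)$.

\noindent(a) If $1\le\gamma<2$, then $\|\nabla V\|_{j,\gamma}+\sup_t\|\cZ^{\le j}V\|_{C^{1-\gamma/2}}\ls\|F\|_{j,\gamma}$.

\noindent(b) If $0<s\le1/2$, then $\rho^s|\cV^{\le j-1}\cT V|\ls\|F\|_{j,3/2}+\|\cT F\|_{j-1,2+2^{-j}s}$.

\noindent(c) If $F\in S^{-\gamma}$ with $0<\gamma<2$, then $\nabla V\in S^{-\gamma}$ and $V-V|_\Sigma\in S^{1-\gamma/2}$.
\end{lem}

\begin{proof}
For every ball $B_R$ of radius $R$,
\begin{equation}\label{balls}
\int_{B_R\cap\Omega}\rho^{-\gamma}\ls R^{3-\gamma/2}\quad(0<\gamma<2),\qquad\int_{B_R\cap\Omega}\rho^{-\gamma}\ls R^{4-\gamma}\quad(2<\gamma<3).
\end{equation}
If $\|F\|_{0,\gamma}\le1$, the same bounds hold for $\int_{B(x,R)}|F|$ when $R\ge c\rho(x)^2$. For smaller $R$ this integral is $O(R^{5/2}\rho(x)^{1-\gamma})$. Summing dyadically in (K) gives $V\in C^{1-\gamma/2}$ in cases (a) and (c), and $|V|\ls\rho^{-2\mu}$ when $\gamma=2+\mu$. The local $W^{1,6}$ estimate on $B_x$ bounds the $L^6$ average of $\nabla V$ by that of $F$ plus $\rho^{-2}\operatorname{osc}V+\sup|V|$, taken on the doubled ball. This controls $\|\nabla V\|_{0,\gamma}$ when $\gamma<2$, and $\|\nabla V\|_{0,2+2\mu}$ when $\gamma=2+\mu$.

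Time derivatives commute with (K), and the fields $\rho^2\del_{x_i}$ are handled by higher local regularity. If $X$ is a spatial field tangent to $\Gamma$, then $[X,V]$ is tangent to $\Gamma$. Its divergence and curl are $XF$ plus a smooth linear expression in $(V,\nabla V)$. Formula (K) applies to it, as one sees by cutting out a shrinking tube around $\Sigma$ and using \eqref{balls}. Induction gives (a). It also gives (b), where the loss $\mu$ doubles at each of the $j$ steps.

In (c), each $\cZ^iV$ is $C^{1-\gamma/2}$, and $|b|+y\ls\rho$. This treats the derivatives in $t$ and $z$. A derivative $b\del_b\cZ^{i-1}V$ is H\"older continuous, and it vanishes on $\Sigma$ because $\cZ^{i-1}V$ is bounded. The remaining fields have size $O(\rho^2)$ and give $O(\rho^{2-\gamma})$.
\end{proof}

\subsection*{Construction}
By the compatibility conditions and Borel's lemma, there are a smooth divergence-free $\bar u$ and a smooth $\bar p$ such that $\bar u$ satisfies the initial and boundary conditions in \eqref{Euler}, and $\bar f=\del_t\bar u+\bar u\cdot\nabla\bar u+\nabla\bar p$ vanishes to infinite order at $t=0$. Here tangential boundary values $\mathbf s$ are adjusted by adding $\curl(y\,n\times\mathbf s)$, cut off away from $\Gamma$. We look for $u=\bar u+v$. With $\zeta=\curl v$, the equation reads
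\begin{equation}\label{veq}
\del_tv+\zeta\times u+f_0+\nabla\big(p-\bar p+\bar u\cdot v+\tfrac12|v|^2\big)=0,\qquad f_0=(\curl\bar u)\times v+\bar f .
\end{equation}
All perturbations are extended by zero to $t<0$, and derivatives are taken across $t=0$.

Fix a large integer $k$ and put $\mu=2^{-k-2}$. For small $\epsilon$ and $T$, let $\cK$ be the set of divergence-free fields $v$, tangent to $\Gamma$, such that for $t\le T$
\[
\|\zeta\|_{k-1,1}+\|\zeta\|_{k,1+\mu}+\|\cT\zeta\|_{k-1,2+\mu}\le\epsilon,\qquad\|\del_t^kv\|\le\sqrt T .
\]
For $v\in\cK$, Lemma~\ref{lem:ell} gives
\begin{equation}\label{vb}
\|\nabla v\|_{k-1,1}+\|\nabla v\|_{k,1+\mu}+\|\cZ^{\le k-1}v\|_{C^{1/2}}+\|\cZ^{\le k}v\|_{C^{(1-\mu)/2}}+\rho^{1/4}|\cV^{\le k-1}\cT v|\ls\epsilon .
\end{equation}
Integration in time gives $\|\nabla v\|_{k-1,1+\mu}\ls T$, and so $\|\cZ^{\le k}v\|\ls\sqrt T$. By interpolation,
\begin{equation}\label{vs}
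\|\cZ^{\le k}v\|_{C^{1/4}}=o(1).
\end{equation}
In this section $o(1)$ refers to $T\to0$, uniformly on $\cK$. We write $D_t=\del_t+u\cdot\nabla$.

\begin{lem}\label{lem:tr}
Let $v\in\cK$, $\gamma\in\mathbb R$ and $\iota\in\{0,1\}$. Suppose that $D_tf=\iota f\cdot\nabla u+F$, that $f=f_-$ on $\Gamma_-$, and that $f,F,f_-$ vanish for $t<0$. Then for $1\le j\le k-1$,
\[
\|f\|_{j,\gamma}+\|\cT f\|_{j-1,\gamma+1}\ls\sup_{\Gamma_-}\rho^\gamma|\cZ^{\le j}f_-|+\|\min(\rho,T)\cV^{\le j}F\|_{0,\gamma}+\sup\rho^{\gamma+1}|\cV^{\le j-1}F| .
\]
For $j=k$ the same holds with $\|f\|_{k-1,\gamma-\mu}$ added on the right.
\end{lem}

\begin{proof}
Near $\Sigma$ put $\sigma^2=y+b^2/(2\bar u\cdot\nabla b)$, so that $\sigma\approx\rho$. By \eqref{vb}, $D_tb=\bar u\cdot\nabla b+O(\epsilon)\ge c$ and $D_ty=-b+O(\rho^2+\epsilon\rho)$. Hence $|D_t\sigma|\ls\epsilon+\rho$. A trajectory that comes close to $\Sigma$ therefore leaves $\Omega$, in both time directions, before $\sigma$ can change by a factor of two. So on every trajectory $\rho$ is comparable to a constant, the lifetime is $O(\min(\rho,T))$, and $\int|\nabla u|\,dt\ls\int dt/\rho\ls1$.

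The backward flow preserves volume, and it maps the part of $B_x$ that has not yet reached $\Gamma_-$ into boundedly many balls of the same type. By Minkowski's inequality, integration along trajectories sends a source $F$ to a function whose $\|\cdot\|_{0,\gamma}$ norm is at most $C\|\min(\rho,T)F\|_{0,\gamma}$.

Near $\Sigma$, divide the equation by $u\cdot\nabla b$. It becomes
\begin{equation}\label{red}
\del_bf=\frac1\rho\Big(\sum_{X\in\cV}a_XXf+a_0f\Big)+\frac F{u\cdot\nabla b}.
\end{equation}
The coefficients are built from $u$, $(u\cdot\nabla y)/\rho$ and $\rho\nabla u$. By \eqref{vb} and $v\cdot n=0$, they are bounded in $\|\cdot\|_{k-1,0}$ and $\|\cdot\|_{k,\mu}$. For $X\in\cV$, the commutator $[X,\del_b]$ is a smooth combination of $\del_b$, of $\cV$, and of $b\del_y=\rho^{-1}(b/\rho)\rho^2\del_y$.

Differentiate \eqref{red}, and use the equations of lower order to eliminate $\del_b$ from the commutators. Then $D_t\cV^{\le j}f$ is a sum of terms $O(\cV^{\le j}F)$ and of terms
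\[
\rho^{-1}(\cV^{i_1}a_*)(\cV^{i_2}f),\qquad i_1,i_2\le j,\quad i_1+i_2\le j+1,
\]
where $a_*$ is one of the coefficients. If $i_1\le k-2$, the factor $\cV^{i_1}a_*$ is bounded, and Gronwall's inequality applies along trajectories. If $i_1=k-1$ or $k$, then $i_2\le2$ and we treat the term as a source. Its $\|\cdot\|_{0,\gamma+1}$ norm is at most $C\|f\|_{3,\gamma}$ or $C\|f\|_{2,\gamma-\mu}$, respectively.

On $\Gamma_-$ we have $u\cdot\nabla y=\rho$ and $\rho\del_b=-b\del_b$. So \eqref{red} expresses the boundary values of $\cV^{\le j}f$ through $\cZ^{\le j}f_-$ and $\rho\cV^{\le j-1}F$. The only unbounded coefficients that can occur here have order $k-1$. They are $O(\rho^{-\mu})$, appear only when $j=k$, and multiply $\cV^{\le1}f$. Finally, \eqref{red} gives the bound on $\del_bf$.

Away from $\Sigma$ these are the standard estimates for a noncharacteristic inflow problem. Since no trajectory approaches $\Sigma$, that theory also justifies the differentiations.
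\end{proof}

As in \cite{AKM}, we shall prescribe the entering vorticity by means of a modified pressure, and recover the velocity on $\Gamma_-$ afterwards. The modification has to be continuous across $\Sigma$. Let $\cN$ map Neumann data to the corresponding harmonic function. The field $\bar u\cdot\nabla v-v\cdot\nabla\bar u=\curl(v\times\bar u)$ has normal trace $-\dv_\Gamma(Uv)$. So for a solution of \eqref{veq},
\begin{equation}\label{ptrue}
p-\bar p=\pi_1+\pi_2+\cN\dv_\Gamma(Uv),\qquad\nabla\pi_1=-Q(2v\cdot\nabla\bar u+\bar f),\quad\nabla\pi_2=-Q(v\cdot\nabla v).
\end{equation}
Let $\Pi$ be the nearest-point projection to $\Gamma$, and let $\omega$ be a mollifier on $\mathbb R^3$ with small support. For $x\in\Gamma$, define $\cS v(x)$ as the tangential part of $\int v(\Pi(x+U(x)s))\omega(s)\,ds$. This operator smooths on the scale $|U|$, is the identity on $\Sigma$, and on $\Gamma_-$ uses only values from $\Gamma_-$. Put $v^e=v$ on $\Gamma_+$ and $v^e=\cS v$ on $\Gamma_-$. With the subscript $\tau$ denoting the tangential part, define
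\[
\pi=\pi_1+\pi_2+\cN\dv_\Gamma(Uv^e),\qquad M=-(\nabla\pi+f_0)_\tau\quad\text{on }\Gamma_- .
\]
The operator $\cA=-\nabla_\Gamma\cN\dv_\Gamma$ is a nonnegative pseudodifferential operator of order one on $\Gamma$.

\begin{lem}\label{lem:M}
If $v\in\cK$, then $|\cZ^{\le k-1}M|+\rho^\mu|\cZ^kM|\ls\epsilon^2+o(1)$ on $\Gamma_-$.
\end{lem}

\begin{proof}
The terms $f_0$ and $\nabla\pi_1$ contribute $o(1)$. This follows from \eqref{vs} and the Schauder estimate for $Q$, commuted with tangent fields.

For the harmonic term, commute $\cZ^{\le k}$ with $\cA$. We obtain terms $\cA'(Uf)$, where $\cA'$ has order one and $f$ is a smooth combination of $\cZ^{\le k}v^e$. The maps $x\mapsto\Pi(x+U(x)s)$ are diffeomorphisms that fix $\Sigma$. Hence $\cZ^{\le k}\cS v$ is $o(1)$ in $C^{1/4}$, and it agrees with $\cZ^{\le k}v$ on $\Sigma$ by the argument for Lemma~\ref{lem:ell}(c). Thus $\|f\|_{C^{1/4}(\Gamma)}=o(1)$. By the smoothing, $|\nabla^if|=o(1)|U|^{1/4-i}$ on $\Gamma_-$ for $i=1,2$.

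Given $x\in\Gamma_-$, write $Uf=Uf(x)+U(f-f(x))$. The first term is smooth. Split the second at distance $c|U(x)|$ from $x$. The near part contributes $o(1)|U(x)|^{1/4}$, by the derivative bounds. In the far part $|U(x')|\ls|x-x'|$ and the kernel is $O(|x-x'|^{-3})$. It therefore contributes $o(1)\int_\Gamma|x-x'|^{-7/4}dx'=o(1)$.

For $\pi_2$, extend $n$ as $-\nabla y$ and apply Lemma~\ref{lem:ell} to the tangent field $V=\nabla\pi_2-(v\cdot\nabla n\cdot v)n$. Up to terms of size $O(\epsilon^2)$ in $\|\cdot\|_{k,3/2}$, its curl is zero and its divergence is $-\tr(\nabla v)^2$. Since $\dv v=0$, we have
\begin{equation}\label{null}
\tr(\nabla v)^2=\sum_Xq_X(Xv,\nabla v),
\end{equation}
where $X$ runs over the spatial fields in $\cT$ and the $q_X$ are smooth bilinear forms. By \eqref{vb} this is $O(\epsilon^2)$ in $\|\cdot\|_{k-1,3/2}$, which settles the orders up to $k-1$.

At order $k$ the same argument covers every term except $q_X(XW,\nabla v)$ with $W=\cZ^kv$. In (K), replace $W$ by $W-W(x)$ and integrate by parts along $X$. By \eqref{vb}, $|X\nabla v|\ls\epsilon\rho^{-9/4}$. Using \eqref{balls}, the contribution of this term is at most
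\[
C\epsilon^2\int_\Omega|x-x'|^{\frac{1-\mu}2}\Big(\frac{\rho(x')^{-1}}{|x-x'|^3}+\frac{\rho(x')^{-9/4}}{|x-x'|^2}\Big)dx'\ls\epsilon^2\rho(x)^{-\mu}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:euler}]
The proof has three steps.

\Step{1. A fixed point.} Given $v\in\cK$, solve
\[
D_t\zeta'=\zeta'\cdot\nabla u-\curl f_0,\qquad\zeta'|_{\Gamma_-}=\frac{n\times M}U,\qquad\zeta'|_{t=0}=0 .
\]
The equation can be written as $\del_t\zeta'+\curl(\zeta'\times u+f_0)+u\dv\zeta'=0$. On $\Gamma_-$ we have
\begin{equation}\label{bc}
\zeta'\cdot n=0,\qquad(\zeta'\times u+f_0)_\tau=-\nabla_\Gamma\pi .
\end{equation}
The normal component of the equation thus gives $\dv\zeta'=0$ on $\Gamma_-$. Since $D_t\dv\zeta'=0$, the divergence vanishes everywhere. Let $v'$ be the divergence-free tangent field with curl $\zeta'$. Then $\del_tv'=-(I-Q)(\zeta'\times u+f_0)$.

The source $\curl f_0$ is $O(1)$ in $\|\cdot\|_{k-1,1}$ and $\|\cdot\|_{k,1+\mu}$, and $O(T)$ in $\|\cdot\|_{k-1,1+\mu}$. By interpolation on $B_x$, its contributions in Lemma~\ref{lem:tr} are $o(1)$. Apply that lemma with $(j,\gamma)=(k-1,1)$ and then with $(k,1+\mu)$. With Lemma~\ref{lem:M} we get
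\[
\|\zeta'\|_{k-1,1}+\|\zeta'\|_{k,1+\mu}+\|\cT\zeta'\|_{k-1,2+\mu}\ls\epsilon^2+o(1).
\]
Also $\|\del_t^kv'\|\le\|\del_t^{k-1}(\zeta'\times u+f_0)\|\ls T$. Choosing first $\epsilon$ and then $T$ small gives $v'\in\cK$.

The set $\cK$ is convex, and compact for uniform convergence. If $v_i\to v$ in $\cK$, then $M_i\to M$ in distributions, and so locally uniformly on $\Gamma_-$ by Lemma~\ref{lem:M}. Any limit of $\zeta_i'$ solves the transport problem for $v$, which has a unique solution. Hence $v\mapsto v'$ is continuous. Schauder's theorem gives a fixed point, and it solves \eqref{veq} for some $p$.

\Step{2. The inflow condition.} Let $U_-=\max(-U,0)$. By \eqref{veq}, \eqref{ptrue} and \eqref{bc},
\[
\del_tv+\nabla_\Gamma\big(\bar u\cdot v+\tfrac12|v|^2\big)+\cA(U_-v)=\cA(U_-\cS v)\qquad\text{on }\Gamma_- .
\]
The surface curl of $v$ is $\zeta\cdot n=0$ there. So the second term is the covariant derivative $\nabla_{u_\tau}v$ plus $O(|v|)$. Multiply by $U_-v$, which lies in $H^1(\Gamma)$ by \eqref{vb}, and integrate. By \eqref{glide} and \eqref{vb}, $-\dv_\Gamma(U_-u_\tau)\ge c-CU_-$ on $\Gamma_-$. Moreover $\cA\ge0$ and $\|U_-\cS v\|_{H^1(\Gamma)}\ls\|v\|_{L^2(\Gamma_-)}$. Therefore
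\[
\frac d{dt}\int_{\Gamma_-}U_-|v|^2+c\int_{\Gamma_-}|v|^2\ls\int_{\Gamma_-}U_-|v|^2+\|U_-v\|_{L^2(\Gamma_-)}\|v\|_{L^2(\Gamma_-)} .
\]
Young's and Gronwall's inequalities give $v=0$ on $\Gamma_-$. Thus $u$ solves \eqref{Euler}.

\Step{3. The expansion.} We have $D_tv=\mathbf a$, where $\mathbf a=-\nabla(p-\bar p)-v\cdot\nabla\bar u-\bar f$. The Neumann datum of $p-\bar p$ in \eqref{ptrue} is a smooth expression in $v$ and $b\cT v$. Extend it to $\Omega$ by the same expression, multiply by $n$, and subtract the result from $\nabla(p-\bar p)$. This gives a tangent field $V$. By \eqref{null}, its divergence and curl are smooth combinations of
\begin{equation}\label{list}
1,\quad v,\quad v\otimes v,\quad\nabla v,\quad v\otimes\nabla v,\quad\cT v\otimes\nabla v,\quad b\nabla\cT v .
\end{equation}
These lie in $S^{-3/2}$. By Lemma~\ref{lem:ell}(c), $\mathbf a-\mathbf a|_\Sigma\in S^{1/4}$. Lemma~\ref{lem:tr} then gives $v\in S^1$ and $\cT v\in S^0$. Since $\dv u=0$, it follows that $\del_y(u\cdot\nabla y)\in S^0$. Hence
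\begin{equation}\label{coef}
u\cdot\nabla y+b\in yS^0,\qquad u\cdot\nabla b-\lambda\in S^1 .
\end{equation}

Let $A$ be an extension of $\mathbf a|_\Sigma/\lambda$ supported near $\Sigma$, and put $v_s=A(b+\sqrt{b^2+2\lambda y})$. Then $v_s=0$ on $\Gamma_-$, and $\cT^iv_s\in S^{1-i}$ for $i\le2$. By \eqref{coef}, $D_tv_s-\mathbf a|_\Sigma\in S^1$.

Suppose that $\mathbf a-\mathbf a|_\Sigma\in S^\theta$ for some $0<\theta<1$. By Lemma~\ref{lem:tr},
\begin{equation}\label{rem}
v-v_s\in S^{1+\theta},\qquad\cT(v-v_s)\in S^\theta .
\end{equation}
Define $V_s$ like $V$, but with $v_s$ in place of $v$ in the Neumann datum and in the Laplacian, the latter written using \eqref{null}. Add a function of $t$ to the Laplacian to make the problem solvable. By \eqref{list} and \eqref{rem}, the divergence and curl of $V-V_s$ lie in $S^{\theta-1}$. By Lemma~\ref{lem:ell}(c), $V-V_s$ differs from its trace on $\Sigma$ by an element of $S^{(1+\theta)/2}$.

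The divergence and curl $F_s$ of $V_s$ satisfy $F_s\in S^{-1}$ and $\cT F_s\in S^{-2}$. By Lemma~\ref{lem:ell}(b) and (c), $\cT V_s\in S^{(\theta-1)/2}$ and $\nabla V_s\in S^{-1}$. Integrating first in $b$ along $\Gamma$ and then in $y$ gives $V_s-V_s|_\Sigma\in S^{(1+\theta)/2}$.

So $\theta$ may be replaced by $(1+\theta)/2$. After finitely many steps $\theta\ge1-\kappa$, and we choose $k$ so large that ten derivatives remain. Since $v\cdot n=0$ on $\Gamma_+$, \eqref{rem} forces $A\cdot n=0$ on $\Sigma$. We may therefore choose the extension with $A\cdot\nabla y=0$. Finally put $u_1=v-v_s+\bar u-G$. The smooth field $\bar u-G$ vanishes on $\Gamma_-$, so it and its $\cT$ derivatives lie in $S^2$. This proves \eqref{exp}.
\end{proof}

\section{Regularization of the Euler Flow}\label{sec:reg}
In this section we prove Lemma~\ref{lem:app}. We replace the singular term in \eqref{exp} by a solution of the inner equation known from the scalar theory \cite{Gr}. The remainder $u_1$ is cut off where $\rho\ls\nu^{1/3}$. A comparable cutoff at the grazing set is used for kinetic boundary layers in \cite{LLS}. Fix a smooth function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[4,\infty)$.

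\begin{lem}\label{lem:prof}
Let $\Phi_0=X+\sqrt{X^2+2Y}$ and $\varrho=(X^2+Y)^{1/2}$. There is a smooth function $\Phi$ on $\{Y\ge0\}$ with
\[
(\del_X-X\del_Y-\del_Y^2)\Phi=1,\qquad\Phi(X,0)=0,
\]
such that $\Psi=\Phi-\Phi_0+2(1-\chi(X))Xe^{-XY}$ satisfies, for $\varrho\ge1$ and $i+j\le10$,
\[
|\del_X^i\del_Y^j\Psi|\ls\varrho^{-2-i-2j}+\mathbf 1_{\{X\ge1\}}X^{-2-i+j}e^{-3XY/4}.
\]
\end{lem}

\begin{proof}
Call the operator $\mathcal L$. The characteristics of $\del_X-X\del_Y$ are the parabolas $X^2+2Y=\text{const}$, which meet the boundary transversally away from the origin. Define $\Phi_{l+1}$ by $(\del_X-X\del_Y)\Phi_{l+1}=\del_Y^2\Phi_l$, with zero data on $\{X<0,\,Y=0\}$. Then $\Phi_l$ is smooth away from the origin and homogeneous of degree $1-3l$ under $(X,Y)\mapsto(sX,s^2Y)$.

For $X>0$, solve successively
\[
(X\del_Y+\del_Y^2)B_l=\del_XB_{l-1},\qquad B_l(X,0)=-\Phi_l(X,0),\qquad B_{-1}=0 .
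\]
The decaying solutions are $B_l=X^{1-3l}p_l(XY)e^{-XY}$, with polynomials $p_l$ and $p_0=-2$. The function
\[
\Phi^K=(1-\chi(\varrho))\sum_{l\le K}\Phi_l+(1-\chi(X))\sum_{l\le K}B_l
\]
vanishes for $Y=0$. The error $1-\mathcal L\Phi^K$ is $O((1+\varrho)^{-3K})$, and each derivative loses at most one power of $1+\varrho$.

Let $\sigma=(X^2+2Y+C_K)^{1/2}$ with $C_K$ large. Then
\[
\mathcal L\big(\sigma^{1-3K}(2+X/\sigma)\big)=\sigma^{-3K}+O(\sigma^{-3K-3})\ge\tfrac12\sigma^{-3K}.
\]
Solve $\mathcal L\Phi'=1-\mathcal L\Phi^K$ for $X>X_0$ with zero initial and boundary data, and let $X_0\to-\infty$. The maximum principle gives $|\Phi'|\ls\sigma^{1-3K}$. Local parabolic estimates give the same bound for the derivatives, with a loss of finitely many powers of $\sigma$ independent of $K$. Take $K$ large and $\Phi=\Phi^K+\Phi'$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:app}]
The statements about $u$ follow from \eqref{exp} and \eqref{coef}. Write $\hat\rho=\rho+\alpha$.

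\Step{1. The boundary values.} Put $\ell=(\nu\lambda)^{1/3}$ and
\[
\phi=\ell\,\Phi(b/\ell,\lambda y/\ell^2),\qquad\phi_0=b+\sqrt{b^2+2\lambda y}.
\]
Then $(\lambda\del_b-b\del_y)(\phi-\phi_0)=\nu\del_y^2\phi$. By Lemma~\ref{lem:prof},
\begin{equation}\label{phib}
|\phi-\phi_0|\ls\nu\hat\rho^{-2}+\nu L/b,\qquad|\cT\phi|\ls1,\qquad|\nabla\phi|+|\cT^2\phi|\ls\hat\rho^{-1}+L .
\end{equation}
The first bound persists after applying $\del_t$, $\del_z$, $\rho\del_b$ or $y\del_y$. Define
\[
\tilde u=G+A\phi+(1-\chi(\rho/\alpha))u_1-\Theta,\qquad\Theta=(1-\chi(b/\alpha))\,u_1|_\Gamma\,e^{-by/\nu},
\]
where $u_1|_\Gamma$ is extended along normals and cut off away from $\Gamma$. Then $\tilde u|_\Gamma=g$ and $\tilde u(0)=u_0$. Since $D_tu=-\nabla p$, the field $\tilde R=(D_t-\nu\Delta)\tilde u+\nabla p$ equals
\[
\big[D_t(A(\phi-\phi_0))-\nu\Delta(A\phi)\big]-D_t(\chi(\rho/\alpha)u_1)-\nu\Delta\big(G+(1-\chi(\rho/\alpha))u_1\big)-(D_t-\nu\Delta)\Theta .
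\]
By \eqref{coef}, $D_t-(\lambda\del_b-b\del_y)$ is a bounded combination of $\del_t,\del_z,\rho\del_b,y\del_y$. So by \eqref{phib} the bracket is $O(\nu\hat\rho^{-2}+\nu L/b)$. By \eqref{exp}, the next two terms are $O(\nu\hat\rho^{-2-\kappa})$. The last term is $O(b^{-\kappa}\nu L/b)$, because $(b\del_y+\nu\del_y^2)e^{-by/\nu}=0$. Hence
\begin{equation}\label{Rt}
|\tilde R|\ls\nu^{1-\kappa}(\hat\rho^{-2}+L/b).
\end{equation}
Since $A$ and $u_1$ vanish at $t=0$, we also have
\begin{equation}\label{ut}
|\nabla\tilde u|\ls1+t(\hat\rho^{-1}+L),\qquad|\cT\tilde u|\ls1 .
\end{equation}

\Step{2. The divergence.} Let $f=\dv\tilde u$ and $\mathsf e=\nu\hat\rho^{-3}+\nu L/b^2$. Where $\rho\ge4\alpha$, the field $\tilde u-u$ is tangent to the level surfaces of $y$, so $f$ involves only its tangential derivatives. Where $\rho\le4\alpha$, we differentiate $\tilde u$ directly. In both cases Lemma~\ref{lem:prof} and \eqref{exp} give
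\[
|f|\ls\nu^{-\kappa}\mathsf e,\qquad|\cT^jf|\ls\nu^{-\kappa}\hat\rho^{1-2j}\mathsf e\quad(1\le j\le3).
\]
The first bound also holds for time derivatives of $f$, and all these bounds survive one application of $\nu\nabla$.

Solve $\Delta q=f$ with $\del_nq=0$. We have $\mathsf e\ls1$ and $\int\mathsf e\,dy\ls\nu/(|b|+\alpha)$, and $\mathsf e\ls\nu r^{-3/2}$ where $y\gtrsim r$. So the integral of $\mathsf e$ over $B(x,s)$ is $O(\nu s|\log\nu|)$ for $s\ge cr(x)$, and $O(\min(s^3,\nu s^2/r(x)))$ for smaller $s$. By (K),
\begin{equation}\label{q0}
|\nabla q|\ls\nu^{1-2\kappa}/r,
\end{equation}
and the same holds for the time derivatives of $\nabla q$.

To estimate further derivatives, integrate $f$ along normals towards $\Gamma$. This writes $f=\dv F$ with
\[
|F|\ls\nu^{1-\kappa}\hat\rho^{-1},\qquad|\cT^jF|\ls\nu^{1-\kappa}\hat\rho^{-2j}\quad(1\le j\le3).
\]
The corresponding $C^\kappa$ norms cost a further factor $\nu^{-\kappa}$. Apply the $C^{1,\kappa}$ Schauder estimate on $\Omega\cap B(x,cr(x))$ to $q$ and, in flattened coordinates, to its tangential derivatives. Together with the equation for $q$, this gives
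\begin{equation}\label{q1}
|\nabla\cT^jq|\ls\nu^{1-2\kappa}r^{-2j}\quad(1\le j\le3),\qquad|\nabla^2q|\ls\nu^{1-2\kappa}r^{-2}+\nu^{-\kappa}\mathsf e .
\end{equation}

The trace $\mathbf s=\nabla q|_\Gamma$ is tangential. Extend it along normals and set
\[
u^c=\curl\Big(y\,\chi\Big(\frac{Cy}{b^2+\alpha^2}\Big)\,n\times\mathbf s\Big),
\]
with $C$ so large that the support lies near $\Gamma$. Then $u^c|_\Gamma=\mathbf s$. On the support, $\hat\rho\approx|b|+\alpha$. So \eqref{q0} and \eqref{q1} give
\begin{equation}\label{uc}
|\nabla^iu^c|\ls\nu^{1-2\kappa}\hat\rho^{-1-2i}\quad(i\le2),\qquad|\cT u^c|\ls\nu^{1-2\kappa}\hat\rho^{-2}.
\end{equation}

\Step{3. The residual.} Put $u^a=\tilde u-\nabla q+u^c$. It is divergence-free and has the required initial and boundary values. The bounds \eqref{app2} follow from \eqref{exp}, \eqref{phib}, \eqref{q0} and \eqref{uc}. Since $\mathsf e\ls\alpha(\hat\rho^{-1}+L)$, the bounds \eqref{ut}, \eqref{q1} and \eqref{uc} give the gradient estimate in \eqref{app1}, as well as $|\cT u^a|\ls1$.

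With $p^a=p+(D_t-\nu\Delta)q$, the residual is
\[
R=\tilde R+\sum_i\del_iq\,\nabla u^i+(D_t-\nu\Delta)u^c+(u^a-u)\cdot\nabla u^a,
\]
where the $u^i$ are the components of $u$. The first term is bounded by \eqref{Rt}. The second is $O(\nu^{1-2\kappa}/(r\rho))$, and the third is $O(\nu^{1-2\kappa}\hat\rho^{-2})$. The fourth is at most
\[
C|u^a-u|\,|\cT u^a|+C|(u^a-u)\cdot\nabla y|\,|\nabla u^a|\ls\nu^{1-2\kappa}\Big(\frac1{r\rho}+\frac Lb\Big).
\]
This proves \eqref{app1}.

Finally, $J=2bA+u_1$ on $\Gamma_+$, and $XY=by/\nu$ in the variables of $\phi$. The statement on $\{b\ge b_0\}$ therefore follows from the bound on $\Psi$ in Lemma~\ref{lem:prof} and from \eqref{q0}--\eqref{uc}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} S.~N. Alekseenko, \emph{Existence and asymptotic representation of weak solutions to the flowing problem under the condition of regular slippage on solid walls}, Siberian Math. J. \textbf{35} (1994).

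\bibitem{AKM} S.~N. Antontsev, A.~V. Kazhikhov and V.~N. Monakhov, \emph{Boundary Value Problems in Mechanics of Nonhomogeneous Fluids}, North-Holland, 1990.

\bibitem{CKN} L. Caffarelli, R. Kohn and L. Nirenberg, \emph{Partial regularity of suitable weak solutions of the Navier--Stokes equations}, Comm. Pure Appl. Math. \textbf{35} (1982), 771--831.

\bibitem{CF} R. Coifman and C. Fefferman, \emph{Weighted norm inequalities for maximal functions and singular integrals}, Studia Math. \textbf{51} (1974), 241--250.

\bibitem{GHT} G.-M. Gie, M. Hamouda and R. Temam, \emph{Asymptotic analysis of the Navier--Stokes equations in a curved domain with a non-characteristic boundary}, Netw. Heterog. Media \textbf{7} (2012), 741--766.

\bibitem{GKM} G.-M. Gie, J.~P. Kelliher and A.~L. Mazzucato, \emph{The 3D Euler equations with inflow, outflow and vorticity boundary conditions}, J. Math. Pures Appl. (2025).

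\bibitem{GS} Y. Giga and H. Sohr, \emph{Abstract $L^p$ estimates for the Cauchy problem with applications to the Navier--Stokes equations in exterior domains}, J. Funct. Anal. \textbf{102} (1991), 72--94.

\bibitem{Gr} J. Grasman, \emph{On the Birth of Boundary Layers}, Mathematical Centre Tracts 36, Amsterdam, 1971.

\bibitem{JT} C.-Y. Jung and R. Temam, \emph{Convection--diffusion equations in a circle: the compatible case}, J. Math. Pures Appl. \textbf{96} (2011), 88--107.

\bibitem{KOS} I. Kukavica, W. O\.za\'nski and M. Sammartino, \emph{The inviscid inflow-outflow problem via analyticity}, arXiv:2310.20439.

\bibitem{LLS} Q. Li, J. Lu and W. Sun, \emph{Validity and regularization of classical half-space equations}, arXiv:1606.01311.

\bibitem{MM} Y. Maekawa and A. Mazzucato, \emph{The inviscid limit and boundary layers for Navier--Stokes flows}, arXiv:1610.05372.

\bibitem{MWW} A.~L. Mazzucato, D. Wang and W. Wei, \emph{On the vanishing viscosity limit for incompressible flows with inflow/outflow boundary conditions}, arXiv:2510.01101.

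\bibitem{So} V.~A. Solonnikov, \emph{The Green's matrices for elliptic boundary value problems. I, II}, Proc. Steklov Inst. Math. \textbf{110} (1970), 123--170, and \textbf{116} (1971), 187--226.

\bibitem{TW} R. Temam and X. Wang, \emph{Boundary layers associated with incompressible Navier--Stokes equations: the noncharacteristic boundary case}, J. Differential Equations \textbf{179} (2002), 647--686.

\bibitem{YMMV} J. Yang, V.~R. Martinez, A.~L. Mazzucato and A.~F. Vasseur, \emph{Energy dissipation near the outflow boundary in the vanishing viscosity limit}, arXiv:2410.13127.

\end{thebibliography}

\end{document}
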